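# The Möbius energy flow pulls knots tight in finite time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the gradient flow of the Möbius energy develops finite-time singularities, for a nonempty open set of smooth initial curves in every nontrivial knot class. At the singular time a prime summand shrinks to a point. We also prove that critical knots of bounded energy are compact modulo Möbius transformations, so that there are finitely many critical values below any level. Finally, we prove the inequality conjectured by Kusner and Sullivan for composite knots near the configurations in which a prime summand has pulled tight. All three results follow from a repulsion estimate between a bubble and the rest of the curve.

## 1. Introduction

A *knot* is a smooth embedded oriented closed curve $\Gamma\subset\mathbb R^3$, and $[\Gamma]$ is its type. O'Hara's Möbius energy [O] is

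$$E(\Gamma)=\iint_{\Gamma\times\Gamma}\Big(\frac1{|x-y|^2}-\frac1{d_\Gamma(x,y)^2}\Big)\,ds\,ds .$$

We use $\mathcal E=E-4\ge0$, which vanishes exactly on round circles. Let $m(K)$ be the infimum of $\mathcal E$ in the knot type $K$. We write $H$ for the $L^2(ds)$-gradient of $\mathcal E$, $\|H\|$ for its $L^2$-norm, and $\kappa$ for the curvature.

### Previous results

Freedman, He and Wang [FHW] proved that $\mathcal E$ is Möbius invariant and has minimizers in prime knot types. They proposed to deform knots by the flow

$$\partial_t\gamma=-H .$$

He [He] obtained short-time existence; see also [B2]. Blatt proved global existence and convergence near local minimizers [B2] and for planar curves [B5]. He also showed that a singularity, should one occur, must concentrate energy [B5]. Global existence is known for related flows that forbid pull-tight [LS, B4]. To my knowledge, it was not known whether the Möbius flow itself can become singular.

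Critical knots are smooth [BRS], and examples are constructed in [KK, BGRM]. The compactness arguments of [FHW, BGRM] give weak convergence within a prime knot type. Kusner and Sullivan [KS] conjectured, on numerical evidence, that composite types have no minimizers because their summands pull apart. In our normalization, the prediction is that $\mathcal E(\Gamma)>m(J)+m(K)$ whenever $[\Gamma]=J\#K$ with $J,K$ nontrivial.

### New results

Let $d_H$ be the Hausdorff distance. A knot close to a fixed knot $\Sigma$ is always understood to be homotopic to $\Sigma$, as an oriented loop, in a tubular neighbourhood.

**Theorem 1 (finite-time pull-tight).** Let $\Sigma$ be a knot of type $J$, possibly trivial, that is not a round circle. Let $K$ be a prime knot type. For small $\varepsilon>0$ the set

$$\mathcal U_\varepsilon=\{\Gamma:\ [\Gamma]=J\#K,\ \ d_H(\Gamma,\Sigma)<\varepsilon,\ \ \mathcal E(\Gamma)<\mathcal E(\Sigma)+m(K)+\varepsilon\}$$

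is nonempty and $C^2$-open. Given $t_0>0$, if $\varepsilon$ is small enough, every flow $\Gamma_t$ starting in $\mathcal U_\varepsilon$ has maximal existence time $T\le t_0$. Moreover, there are times $t_k\uparrow T$ such that:

1. $\Gamma_{t_k}$ can be changed into a knot of type $J$ inside a ball whose radius tends to $0$;
2. $(T-t_k)^{1/3}\max_{\Gamma_{t_k}}|\kappa|\to\infty$, so the blow-up is faster than self-similar.

Every nontrivial knot type has the form $J\#K$ with $K$ prime. Thus singularities occur even in prime types, where minimizers exist.

**Theorem 2 (compactness).** Let $\Lambda<\infty$.

(a) Suppose that $\mathcal E(\Gamma_k)\le\Lambda$, that $\|H_{\Gamma_k}\|$ is bounded, and that $\Gamma_k$ converges in $d_H$ to a compact set which is neither a point nor a round circle. Then the curvatures of the $\Gamma_k$ are uniformly bounded.

(b) The critical knots with $\mathcal E\le\Lambda$ form a $C^\infty$-compact set modulo Möbius transformations and reparametrization. There are only finitely many critical values in $[0,\Lambda]$.

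**Theorem 3 (local Kusner–Sullivan inequality).** Let $\Sigma$ have nontrivial type $J$, for example a minimizer in $J$, and let $K$ be prime. Every knot $\Gamma$ of type $J\#K$ with $d_H(\Gamma,\Sigma)$ sufficiently small satisfies $\mathcal E(\Gamma)>m(J)+m(K)$.

We do not prove the global Kusner–Sullivan conjecture, and we do not decide whether the flow of an unknot can become singular.

### Method

The starting point is the fact, exploited in [B3], that a curve of finite energy is almost straight at small scales. We show that an almost critical curve is close to a *circle* away from its bubbles, with an error that decays at the power $7/4$ of the ratio of scales.

Across a neck, the two sides interact to leading order through the product of their excess lengths. This interaction is positive. Because $7/4>1$, it dominates the terms of indefinite sign. Because $7/4>3/2$, a bubble also cannot re-expand along the flow.

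The decay argument follows the pattern of excess-decay proofs, in the scaling form of Simon [Si]. Finite-time bubbling [CDY] and repulsion of bubbles [T] for harmonic maps are the guiding analogies.

## 2. Preliminaries

We fix $\Lambda$ and consider knots with $\mathcal E\le\Lambda$. Constants $c,C>0$ may depend on $\Lambda$. In statements about sequences they may also depend on the sequence, but not on its index. We pass to subsequences freely. We write $E(\Gamma;U)$ for the integral defining $E$, restricted to $(\Gamma\cap U)^2$.

We use four published results.

**(F1)** [O, FHW] $\mathcal E$ extends Möbius invariantly to knots in $S^3=\mathbb R^3\cup\{\infty\}$. For a knot through $\infty$ it equals $E(\Gamma;\mathbb R^3)$. The *chord-arc bound* $d_\Gamma(x,y)\le C|x-y|$ holds. In particular, $\Gamma\cap B(x,r)$ has length at most $Cr$.

**(F2)** [B5, Theorem 3.1] There is $\varepsilon_0(\Lambda)>0$ with the following property. If $E(\Gamma;B(x,r))\le\varepsilon_0$ for all $x$, then the flow from $\Gamma$ exists beyond time $r^3$, and at that time $|\partial_s^j\gamma|\le C_jr^{1-j}$ for all $j\ge1$. By (F1), the hypothesis holds with $r=c/\max|\kappa|$.

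**(F3)** [B2] In an $H^3$-neighbourhood of a smooth critical knot $\Gamma_*$, the Łojasiewicz inequality $|\mathcal E(\Gamma)-\mathcal E(\Gamma_*)|^{\alpha}\le C\|H_\Gamma\|$ holds for some $\alpha>0$. We use this only for the last sentence of Theorem 2.

**(F4)** [Sch] Oriented knot types factor uniquely into primes.

### First variation

For a regular parametrization $\gamma$ on $\mathbb R/\mathbb Z$, let

$$\Omega_\gamma(s,t)=\frac{|\gamma'(s)|\,|\gamma'(t)|}{|\gamma(s)-\gamma(t)|^2}.$$

This function is Möbius invariant. Integrating the second term of $E$ explicitly gives

$$\mathcal E(\gamma)=\lim_{\epsilon\to0}\Big(\iint_{|s-t|>\epsilon}\Omega_\gamma-\frac2\epsilon\Big),\qquad \mathcal E(\gamma_1)-\mathcal E(\gamma_0)=\iint(\Omega_{\gamma_1}-\Omega_{\gamma_0}).\tag{1}$$

The last integrand is smooth. Hence, for a smooth vector field $X$,

$$d\mathcal E_\Gamma(X)=\int_\Gamma H\cdot X\,ds=\iint\Psi_X\,\Omega_\gamma,\tag{2}$$

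where, with $\tau$ the unit tangent,

$$\Psi_X(x,y)=\tau_x\cdot DX(x)\tau_x+\tau_y\cdot DX(y)\tau_y-2\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}.$$

The function $\Psi_X$ is the variation of $\log\Omega$. It therefore makes sense on $S^3$, and it vanishes when $X$ agrees with one and the same Möbius vector field near $x$ and near $y$.

### Graphs

Write points as $(t,z)\in\mathbb R\times\mathbb R^2$, and let $\ell=\{z=0\}\cup\{\infty\}$. Let $W$ be a finite union of disjoint compact intervals. Put $\gamma_v(t)=(t,v(t))$ and $w=t-s$. Then

$$Q(v)=\iint_{W^2}(\Omega_{\gamma_v}-w^{-2}),\qquad Q_X(v)=\iint_{W^2}\Psi_X\Omega_{\gamma_v}\tag{3}$$

are smooth functions of $v\in C^{2,1/2}(W,\mathbb R^2)$.

Indeed, difference quotients of $C^{2,1/2}$ functions lie in the Banach algebra $C^{1,1/2}(W^2)$. So $w^2$ times either integrand is an element $G_v$ of this algebra that depends smoothly on $v$. It is symmetric and vanishes on the diagonal. Any such $G$ satisfies $|G|\le C\|G\|_{C^{1,1/2}}|w|^{3/2}$, so integration against $w^{-2}$ is a bounded linear functional.

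## 3. Decay towards circles

### Flatness

A point $p=(x,r)$ of hyperbolic space $\mathbb H^4=\mathbb R^3\times(0,\infty)$ determines the round metric

$$g_p=\Big(\frac{2r}{r^2+|y-x|^2}\Big)^2|dy|^2$$

on $S^3$. This assignment is Möbius equivariant. Lengths in $g_p$ and $g_q$ differ by a factor of at most $e^{d(p,q)}$, where $d$ is the hyperbolic distance. Also $d((x,r),(x',r'))\ge|\log(r/r')|$. Put $o=(0,1)$.

We write $\operatorname{dist}_p$, $ds_p$ and $d_p$ for distance, arclength and Hausdorff distance in $g_p$. By (F1), a $g_p$-ball of radius $\eta$ contains $g_p$-length at most $C\eta$ of $\Gamma$. Define

$$\beta(p)=\beta_\Gamma(p)=\min_{Z}\int_\Gamma\operatorname{dist}_p(\cdot,Z)\,ds_p,$$

where $Z$ ranges over circles in $S^3$, and choose a minimizer $Z_p$. Then

$$\beta\le C,\qquad \beta(q)\le e^{2d(p,q)}\beta(p).\tag{4}$$

**Lemma 4.** For every $\varepsilon>0$ there are $R,c>0$, depending only on $\varepsilon$ and $\Lambda$, with the following property. Suppose $\beta(x,r)\ge\varepsilon$ and $\operatorname{diam}\Gamma\in[Rr,\infty]$. Then $B(x,Rr)$ contains an arc $I\subset\Gamma$, shortest between its endpoints, such that $E(\Gamma;I)\ge c$ and the length of $I$ exceeds its chord by at least $cr$.

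*Proof.* Otherwise there are counterexamples with $(x,r)=o$, $R_k\to\infty$ and $c_k\to0$. Since $\beta(o)\ge\varepsilon$, they all meet a fixed ball. By the chord-arc bound, arclength parametrizations converge locally uniformly to a bi-Lipschitz curve $\gamma:\mathbb R\to\mathbb R^3$, and $\Gamma_k\to\gamma(\mathbb R)\cup\{\infty\}$ in $S^3$.

The limit is not a line, because $\beta(o)\ge\varepsilon$. So $|\gamma(t)-\gamma(s)|<t-s$ for some $s<t$. By Fatou's lemma, the arcs $\gamma_k([s,t])$ give a contradiction. ∎

For a knot in $\mathbb R^3$, let $\mathcal P=\{(x,r):x\in\Gamma,\ 0<r\le\operatorname{diam}\Gamma\}$. For $p=(x,r)\in\mathcal P$ and circles $Z,Z'$ we have

$$d_p(Z,Z')\le C\int_\Gamma\big(\operatorname{dist}_p(\cdot,Z)+\operatorname{dist}_p(\cdot,Z')\big)\,ds_p.\tag{5}$$

To see this, intersect $\Gamma$ with three separated spherical shells in $B(x,r/2)$. Each intersection has $g_p$-length at least $c$. Each therefore contains a point where the integrand is at most $C$ times the integral. A circle depends in a Lipschitz way on three separated points, which gives (5).

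In particular, $d_p(Z_p,Z_q)\le C\beta(p)$ when $d(p,q)$ is bounded.

Let $O_y$ be the osculating circle at $y\in\Gamma$. For a fixed knot, $\operatorname{dist}(x,O_y)=O(|x-y|^3)$ for $x\in\Gamma$. It follows that

$$\beta(y,r)\le\int_\Gamma\operatorname{dist}_{(y,r)}(\cdot,O_y)\,ds_{(y,r)}=O(r^2|\log r|)\qquad(r\to0),\tag{6}$$

uniformly in $y$, with a constant depending on the knot. Summing (5) over dyadic scales, and using (6) to identify the limit, we get

$$d_{(y,r)}(O_y,Z_{(y,r)})\le C\sum_{j\ge0}2^j\beta(y,2^{-j}r),\qquad(y,r)\in\mathcal P.\tag{7}$$

### Flat sequences

We *normalize at* $p=(x,r)\in\mathcal P$ by applying $y\mapsto(y-x)/r$. This sends $p$ to $o$ and multiplies $\|H\|$ by $r^{3/2}$.

Let $0<\delta_k\to0$. A normalized sequence $\Gamma_k$ is *$\delta_k$-flat* if the following two conditions hold.

- $\beta_k(o)+\|H_k\|\le C\delta_k$.
- There is a finite set $S_0\subset\mathbb R^3$ such that, for each compact $U\subset\mathbb R^3\setminus S_0$ and all large $k$,
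$$\beta_k(y,r)\le C_U\,\delta_k\,r^{3/2}\qquad(y\in\Gamma_k\cap U,\ r\le1).$$

**Lemma 5 (straightening).** Given a $\delta_k$-flat sequence, there are, along a subsequence, orientation-preserving Möbius maps $A_k\to A$ and a finite set $S\subset\ell$ containing $0$ and $\infty$, with the following properties. We have $A(0)=0$, and $A(\infty)=\infty$ if $\operatorname{diam}\Gamma_k\to\infty$. The knots $\tilde\Gamma_k=A_k\Gamma_k$ converge to $\ell$ in $S^3$, and:

1. $\int_{\tilde\Gamma_k}\operatorname{dist}_o(\cdot,\ell)\,ds_o\le C\delta_k$;
2. near each compact interval of $\ell\setminus S$, $\tilde\Gamma_k$ is the graph of a function $u_k$ with $\|u_k\|_{C^{2,1/2}}\le C\delta_k$, where $C$ depends on the interval;
3. $\|H_{\tilde\Gamma_k}\|_{L^2(B_R)}\le C_R\|H_k\|$ for each $R$ and all large $k$.

*Proof.* The circles $Z_o$ converge to a circle $Z$ through $0$. By the chord-arc bound, $\Gamma_k$ converges to a Jordan curve in $S^3$. This curve lies in $Z$, so it equals $Z$. Choose convergent $A_k$ with $A_kZ_o=\ell$ and with the stated normalization. Then (1) is immediate. Property (3) holds because the conformal factor of $A_k$ is bounded above and below on $\Gamma_k\cap A_k^{-1}(B_R)$.

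Away from $S_0$ and $\infty$, (7) gives $d_o(O_y,Z_{(y,r)})\le C\delta_kr^{1/2}$. Take $r=1$, and then $r=|y-y'|$, and use (5). This gives

$$d_o(O_y,Z_o)\le C\delta_k,\qquad d_o(O_y,O_{y'})\le C\delta_k|y-y'|^{1/2}.$$

Möbius maps preserve osculating circles. The first bound therefore makes the height, slope and curvature of $\tilde\Gamma_k$ over $\ell$ of size $O(\delta_k)$, away from a finite set. The chord-arc bound allows only one sheet. The second bound is the Hölder estimate for $u_k''$. ∎

From now on $\theta=7/4$.

**Lemma 6 (improvement of flatness).** Let $\Gamma_k$ be $\delta_k$-flat, with $\|H_k\|=o(\delta_k)$. Suppose there is $C$ such that, for every $R$ and all large $k$,

$$\beta_k(q)\le C\delta_ke^{\theta d(o,q)}\qquad(q\in\mathcal P,\ d(o,q)\le R).\tag{8}$$

Then $\beta_k(o)=o(\delta_k)$ along a subsequence.

*Proof.* **Step 1: the distance to $Z_o$ does not concentrate.** Fix a point $\xi$ of the limit circle, and let $N_j$ be the $g_o$-ball of radius $2^{-j}$ about $\xi$. If $\xi\ne\infty$, choose $y_k\in\Gamma_k$ tending to $\xi$ and put $q_j=(y_k,2^{-j})$. If $\xi=\infty$, put $q_j=(0,2^j)$.

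Fix $j$ and let $k$ be large. For $i\le j$ we have $\beta_k(q_i)\le C\delta_k2^{\theta i}$, and the circles $Z_{q_i}$ tend to the limit circle. On the tripled ball $3N_i$, lengths in $g_o$ are comparable to $2^{-i}$ times lengths in $g_{q_i}$. Comparing consecutive circles by (5), we get for $x\in N_j$

$$\operatorname{dist}_o(x,Z_o)\le C2^{-j}\operatorname{dist}_{q_j}(x,Z_{q_j})+C\delta_k\sum_{i=0}^j2^{(\theta-1)i}.$$

Integration gives

$$\limsup_{k\to\infty}\frac1{\delta_k}\int_{\Gamma_k\cap N_j}\operatorname{dist}_o(\cdot,Z_o)\,ds_o\le C2^{-(2-\theta)j}.\tag{9}$$

Now straighten the sequence. The functions $u_k/\delta_k$ converge in $C^2_{\rm loc}(\ell\setminus S)$ to a function $u$ with $\int|u|(1+t^2)^{-2}dt<\infty$.

**Step 2: the limit equation.** Let $\phi\in C_c^\infty(\mathbb R,\mathbb R^2)$ be a polynomial of degree at most two near each finite point of $S$. Put

$$X_\phi(t,z)=\Big(-\phi'\cdot z,\ \ \phi+\tfrac12|z|^2\phi''-(\phi''\cdot z)z\Big).$$

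Let $X$ be $X_\phi$ multiplied by a cutoff in $|z|$ that equals $1$ for $|z|\le1$. When $\phi$ has degree at most two, $X_\phi$ is a Möbius field. So $X$ is a Möbius field near each point of $S$.

On $\ell$, the field $X$ is normal to $\ell$ and $DX$ is antisymmetric. Hence $\Psi_X(x,y)=0$ for $x,y\in\ell$, whatever the tangent directions are. For pairs at a fixed positive spherical distance it follows that

$$|\Psi_X(x,y)|\le C\big(\operatorname{dist}_o(x,\ell)+\operatorname{dist}_o(y,\ell)\big).$$

Consider in (2) the pairs with at least one point in the spherical $\eta$-neighbourhood of $S$. Either $\Psi_X=0$, or the last estimate applies with $C$ independent of $\eta$. By (9) and the length bound, these pairs contribute at most $\epsilon(\eta)\delta_k$ for large $k$, where $\epsilon(\eta)\to0$ as $\eta\to0$.

The other pairs lie over a compact set $W\subset\ell\setminus S$. Since $Q_X(0)=0$, they contribute $DQ_X(0)u_k+O(\delta_k^2)$. Write $\Delta f=f(t)-f(s)$. On the graph of $v$, the part of $\Psi_X$ linear in $v$ is

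$$-\phi''(s)\cdot v(s)-\phi''(t)\cdot v(t)+\frac{2\Delta(\phi'\cdot v)}w-\frac{2\Delta\phi\cdot\Delta v}{w^2}.$$

Therefore

$$DQ_X(0)v=4\int_Wv(s)\cdot\ \mathrm{p.v.}\!\int_W\frac{\phi(t)-\phi(s)-w\phi'(s)-\frac12w^2\phi''(s)}{w^4}\,dt\,ds .$$

As $W$ exhausts $\ell\setminus S$, the inner integral is bounded by $C(1+|s|)^{-4}$. Here we use that its integrand vanishes when $s$ and $t$ are near the same point of $S$. By the Fourier transform, the inner integral converges to $\frac\pi6|D|^3\phi(s)$, where $|D|=(-\partial^2)^{1/2}$.

Since $d\mathcal E_{\tilde\Gamma_k}(X)=o(\delta_k)$, we conclude that

$$\int u\cdot|D|^3\phi=0.\tag{10}$$

**Step 3: $u$ is quadratic.** Let $\phi\in C_c^\infty$ be arbitrary. Near each finite $s_0\in S$, subtract from $\phi$ its second-order Taylor remainder, cut off at scale $\eta$. The subtracted function $e_\eta$ satisfies $|e_\eta^{(j)}|\le C\eta^{3-j}$ for $j\le4$. Hence

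$$\big||D|^3e_\eta(s)\big|\le C\min\big(1,\eta^4|s-s_0|^{-4}\big).$$

By dominated convergence, (10) holds for all $\phi\in C_c^\infty$, and then for all Schwartz functions. So $\hat u$ is supported at the origin, and $u$ is a polynomial. Its weighted integrability forces degree at most two.

The circle $\exp(\delta_kX_u)\ell$ is at spherical distance $O(\delta_k)$ from $\ell$. Over bounded intervals it is the graph of $\delta_ku+O(\delta_k^2)$. Use it as a competitor in the definition of $\beta$, estimating near $S$ by (9). This gives $\beta_{\tilde\Gamma_k}(o)=o(\delta_k)$. The maps $A_k$ are uniformly bi-Lipschitz for $g_o$, so the lemma follows. ∎

We apply Lemma 6 twice.

**Proposition 7.** There is $\varepsilon_1(\Lambda)>0$ such that, if $o\in\mathcal P$ and $E(\Gamma;B_1)\le\varepsilon_1$, then

$$\beta(y,r)\le Cr^{3/2}\big(\beta(o)+\|H\|\big)\qquad(y\in\Gamma\cap B_{1/2},\ r\le1).$$

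Consequently, every normalized sequence with $\beta_k(o)+\|H_k\|\le C\delta_k\to0$ has a $\delta_k$-flat subsequence.

*Proof.* Put $N=\beta(o)+\|H\|$, which we may assume positive, and $\sigma(y)=1-|y|$. By (6),

$$M=\sup\big\{N^{-1}\beta(y,r)\,r^{-3/2}\sigma(y)^{7/2}:\ y\in\Gamma\cap B_1,\ r\le\sigma(y)\big\}$$

is finite. By (4), it suffices to bound $M$. Suppose that $E(\Gamma_k;B_1)\to0$ and $M_k\to\infty$. Choose $(y_k,r_k)$ realizing at least $M_k/2$. Put $\sigma_k=\sigma(y_k)$ and $\delta_k=\beta_k(y_k,r_k)$.

By (4), $\delta_k\le Cr_k^{-2}N_k$, so $\sigma_k/r_k\to\infty$. Lemma 4 then gives $\delta_k\to0$. By the choice of $(y_k,r_k)$, we have $r_k^{3/2}\|H_k\|\le2\delta_k/M_k$ and

$$\beta_k(y,r)\le C\delta_k(r/r_k)^{3/2}\qquad(y\in\Gamma_k,\ |y-y_k|\le\sigma_k/2,\ r\le\sigma_k/2).$$

After normalization at $(y_k,r_k)$, Lemma 6 gives $\delta_k=o(\delta_k)$, a contradiction.

For the last assertion, take a vague limit of the energy measures on $\mathbb R^3\times\mathbb R^3$. Let $S_0$ be the finite set of points $\xi$ for which $(\xi,\xi)$ has mass at least $\varepsilon_1/2$. Near every other point, apply the first assertion at a fixed small scale, together with (4). ∎

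**Proposition 8 (decay).** There is $\varepsilon_*=\varepsilon_*(\Lambda)>0$ such that, with $\mathcal B=\{q\in\mathcal P:\beta(q)\ge\varepsilon_*\}$,

$$\beta(p)\le C\big(e^{-\theta d(p,\mathcal B)}+r^{3/2}\|H\|\big)\qquad\text{for all }p=(x,r)\in\mathcal P.$$

The first term is $0$ if $\mathcal B$ is empty.

*Proof.* Otherwise there are knots $\Gamma_k$ and numbers $h_k>\|H_k\|$ such that, with

$$\mathcal B_k=\{q\in\mathcal P:\beta_k(q)\ge1/k\},\qquad \omega_k(p)=e^{-\theta d(p,\mathcal B_k)}+r^{3/2}h_k,$$

we have $M_k=\sup_{\mathcal P}\beta_k/\omega_k\to\infty$. Each $M_k$ is finite by (6). Choose $p_k=(x_k,r_k)$ realizing at least $M_k/2$, and put $\delta_k=\beta_k(p_k)$.

Since $\beta_k\le C$, we have $\omega_k(p_k)\to0$. So $p_k\notin\mathcal B_k$, and $\delta_k\to0$. Also $r_k^{3/2}\|H_k\|\le2\delta_k/M_k$. By Proposition 7, a subsequence normalized at $p_k$ is $\delta_k$-flat. The inequality $\omega_k(q)\le e^{\theta d(p_k,q)}\omega_k(p_k)$ gives (8). Lemma 6 now yields a contradiction. ∎

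Let $c_*=c_*(\Lambda)\in(0,1]$ be the constant $c$ of Lemma 4 for $\varepsilon=\varepsilon_*$.

## 4. Repulsion across a neck

Take a straightened $\delta_k$-flat sequence, and drop the index $k$. Let $\varrho\in(0,1/4)$ be a small absolute constant, fixed below. After a fixed dilation, $S$ is disjoint from $\{0<|t|\le8/\varrho\}$.

Choose a cutoff $\chi$ that equals $1$ on $\{\varrho/2\le|t|\le2/\varrho\}$ and is supported in $W_0=\{\varrho/4\le|t|\le4/\varrho\}$. Replacing the graph function $u_k$ by $(1-\chi)u_k$ changes $\tilde\Gamma$ into an isotopic knot $\hat\Gamma$. It consists of an inner arc $I_1\subset\bar B_\varrho$, two segments of $\ell$, and an outer arc $I_2$ outside $B_{1/\varrho}$. Define

$$\Gamma^1=I_1\cup(\ell\setminus B_\varrho),\qquad\Gamma^2=I_2\cup(\ell\cap B_{1/\varrho}).$$

These are smooth knots in $S^3$, and $[\Gamma]=[\Gamma^1]\#[\Gamma^2]$.

Let $\iota(x)=x/|x|^2$. The arcs $I_1$ and $\iota I_2$ both have the chord $\ell\cap\bar B_\varrho$. Write their lengths as $2\varrho+\mu_1$ and $2\varrho+\mu_2$. The *excess lengths* $\mu_i\ge0$ tend to $0$, by Lemma 5 and the length bound near $S$.

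**Lemma 9 (repulsion).** For large $k$,

$$\mathcal E(\Gamma)\ge\mathcal E(\Gamma^1)+\mathcal E(\Gamma^2)+\mu_1\mu_2-C\delta^2,\qquad\quad \mu_1\mu_2^2\le C\delta^2 .$$

*Proof.* Let $X(x)=\zeta(|x|)x$, where $\zeta$ is smooth, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$.

**Step 1: flattening costs $O(\delta^2)$.** We claim that

$$\mathcal E(\tilde\Gamma)-\mathcal E(\hat\Gamma)=O(\delta^2),\qquad d\mathcal E_{\tilde\Gamma}(X)-d\mathcal E_{\hat\Gamma}(X)=O(\delta^2).\tag{11}$$

Use (1) and (2), and put $W=\{\varrho/8\le|t|\le8/\varrho\}$. Pairs with both points over $W$ give the functionals (3). These are smooth, and they are even by the symmetry $z\mapsto-z$. So these pairs contribute $O(\delta^2)$ to the differences.

The only other pairs that change have one point over $W_0$ and the other point $y$ off the graph over $W$. They give expressions

$$\int_{W_0}\int F\big(t,v(t),v'(t);y\big)\,ds_o(y)\,dt,$$

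where $F$ has bounded derivatives. It does not depend on the tangent at $y$, because $X$ is a Möbius field near $y$. By symmetry, the derivative of $F$ in $(v,v')$ at $(0,0)$ vanishes when $y\in\ell$. That derivative is therefore $O(\operatorname{dist}_o(y,\ell))$, and its integral in $y$ is $O(\delta)$. Taylor's formula now gives (11).

**Step 2: exact formulas.** Let $\nu_1$ be arclength on $I_1$ minus arclength on its chord. Define $\nu_2$ in the same way from $\iota I_2$.

Parametrize $\hat\Gamma,\Gamma^1,\Gamma^2,\ell$ so that they agree on their common parts. Then $\Omega_{\hat\Gamma}-\Omega_{\Gamma^1}-\Omega_{\Gamma^2}+\Omega_\ell$ vanishes unless one parameter is inner and the other is outer. Using (1) and inverting the outer variable, we get

$$\mathcal E(\hat\Gamma)=\mathcal E(\Gamma^1)+\mathcal E(\Gamma^2)+2\iint F_0\,d\nu_1d\nu_2,\qquad F_0=\frac1{1-2x\cdot y+|x|^2|y|^2}.$$

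The flow of $X$ dilates $I_1$, fixes $I_2$ and preserves $\ell$. It does not change $\mathcal E(\Gamma^1)$ or $\mathcal E(\Gamma^2)$. Hence

$$d\mathcal E_{\hat\Gamma}(X)=2\iint F_1\,d\nu_1d\nu_2,\qquad F_1=(1-|x|^2|y|^2)F_0^2 .$$

**Step 3: positivity.** We show, for $F=F_0$ and $F=F_1$, that

$$2\iint F\,d\nu_1d\nu_2\ge\mu_1\mu_2-C\delta^2.\tag{12}$$

Let $\pi$ be the orthogonal projection onto the axis. It is $1$-Lipschitz and maps each arc onto its chord. So $\pi_*\nu_i$ is a *nonnegative* measure of mass $\mu_i$.

An arc of length $2\varrho+\mu_i\le3\varrho$ with this chord satisfies

$$\sup|z|^2\le\tfrac14\big((2\varrho+\mu_i)^2-4\varrho^2\big)\le2\varrho\mu_i,\qquad\int|z|^2ds\le6\varrho^2\mu_i .$$

Also $\int|z|\,ds\le C\delta$ on both arcs, by Lemma 5, since $\iota$ is an isometry of $g_o$.

For $x=(s,z)$ and $y=(t,z')$, write

$$F(x,y)=F(\pi x,\pi y)+\big[F(x,\pi y)-F(\pi x,\pi y)\big]+\big[F(\pi x,y)-F(\pi x,\pi y)\big]+O(|z||z'|).$$

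The first term integrates to at least $(1-C_0\varrho^2)\mu_1\mu_2$, where $C_0$ denotes an absolute constant. The first bracket is $O(|z|^2)$ by symmetry, and it depends on $y$ only through $\pi y$. Its integral is therefore at most $C_0\varrho^2\mu_1\mu_2$ in absolute value. The same holds for the second bracket. The remainder integrates to $O(\delta^2)$. Fixing $\varrho$ small gives (12).

The first inequality of the lemma follows from (11) and (12).

For the second, let $e$ be the direction of the oriented chord of $I_1$. Then $\int_{I_1}|\tau-e|^2ds=2\mu_1$. Together with the height bound and Lemma 5, this shows that the component of $X$ normal to $\tilde\Gamma$ has $L^2$-norm at most $C(\mu_1^{1/2}+\delta)$. Since $H$ is normal,

$$\mu_1\mu_2-C\delta^2\le d\mathcal E_{\tilde\Gamma}(X)\le C\delta\,(\mu_1^{1/2}+\delta).$$

Multiply by $\mu_2\le1$ and use Young's inequality. ∎

**Proposition 10 (cutting off a bubble).** Let $\Gamma_k$ converge in $d_H$ to a compact set $\Gamma_\infty$ that is neither a point nor a round circle. Put

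$$\rho_k=d_H(\Gamma_k,\Gamma_\infty),\qquad h_k=1+\|H_k\|,\qquad\eta_k=\rho_k^{3/2}h_k,$$

and assume $\eta_k\to0$. Along a subsequence, one of the following holds.

**(A)** $\max_{\Gamma_k}|\kappa|\le Ch_k^{2/3}$.

**(B)** There are numbers $0<a_k\le C\rho_k$ and $r_k>0$ with $r_k^2=o(a_k)$, and knots $\Gamma_k^1,\Gamma_k^2$, such that:

- $[\Gamma_k]=[\Gamma_k^1]\#[\Gamma_k^2]$ and $\mathcal E(\Gamma_k^1)\ge c_*$;
- $\Gamma_k^2$ arises from $\Gamma_k$ by replacing one arc of length $O(r_k)$ by another such arc;
- $\max_{\Gamma_k}|\kappa|\ge c/a_k$ and $h_k\ge ca_k^{-1/18}$;
- the energies satisfy
$$\mathcal E(\Gamma_k)\ge\mathcal E(\Gamma_k^1)+\mathcal E(\Gamma_k^2)+ca_k-C\eta_k^{14/13}.\tag{13}$$

*Proof.* **A gap in scales.** Arclength parametrizations converge to a bi-Lipschitz parametrization $\gamma$ of $\Gamma_\infty$. The function $|\gamma(s)-\gamma(t)|^{-2}-|s-t|^{-2}$ is nonnegative, and it is integrable by Fatou's lemma. By absolute continuity of the integral, every blow-up of $\Gamma_\infty$, even with moving centres, is a line.

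Thus $\beta_k(y_k,s_k)\to0$ whenever $y_k\in\Gamma_k$, $s_k\to0$ and $\rho_k/s_k\to0$. It follows that there are $r_0,C_1>0$ such that, for large $k$, the set $\mathcal B_k$ of Proposition 8 has no element with scale in $(C_1\rho_k,r_0]$.

**Case A.** Suppose $\mathcal B_k$ has no element of scale at most $r_0$. Proposition 8 gives $\beta_k(y,r)\le Cr^{3/2}h_k$ on $\mathcal P$. Take $r=ch_k^{-2/3}$ with $c$ small. Then $Z_{(y,r)}$ has $g_{(y,r)}$-diameter bounded below, and by (7) so does $O_y$. This is (A).

**Case B.** Otherwise choose $(y_k,a_k)\in\mathcal B_k$ with $a_k\le r_0$ maximal. Then $a_k\le C_1\rho_k$. Dropping indices, set

$$r=a^{7/13}h^{-4/13},\qquad\delta=(a/r)^{7/4}=r^{3/2}h=(a^{3/2}h)^{7/13}.$$

Then $\delta\le C\eta^{7/13}\to0$, $a/r\to0$, and $r^2\le a^{14/13}=o(a)$.

The distance from $(y,r)$ to $\mathcal B$ is at least $\min(\log(r/a),\log(r_0/r))$. Proposition 8 gives $\beta(y,r)\le C\delta$. Normalize at $(y,r)$. By Proposition 7 we can straighten and apply Lemma 9. We transport $\Gamma^2$ back to the original coordinates.

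In the straightened coordinates, $(y,a)$ becomes a point $(x',r')\in\mathbb H^4$ with $x'\to0$ and $r'$ comparable to $a/r$. Lemma 4 gives a subarc of $I_1$ which shows that

$$\mathcal E(\Gamma^1)\ge c_*,\qquad\mu_1\ge ca/r.$$

In the original coordinates, Lemma 4 gives an arc of length $O(a)$ with excess at least $ca$. So $\max|\kappa|\ge c/a$.

Since $\Gamma_\infty$ is not contained in a circle, $\beta_k(y,1)\ge c$. Under normalization, straightening and $\iota$, the point $(y,1)$ becomes $(x'',r'')$ with $x''\to0$ and $r''$ comparable to $r$. Here we use $A(\infty)=\infty$. Lemma 4, applied to $\iota\tilde\Gamma$, gives

$$\mu_2\ge cr.$$

The first inequality of Lemma 9 now gives (13). The second gives $ar\le Cr^3h^2$, that is, $a\le Ca^{14/13}h^{18/13}$. Hence $h\ge ca^{-1/18}$. ∎

### Proof of Theorem 2

(a) Here $h_k$ is bounded. So $\eta_k\to0$, and alternative (B) is impossible. Every subsequence therefore has a further subsequence satisfying (A).

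(b) Round circles form one Möbius orbit, so consider non-round critical knots $\Gamma_k$. By Proposition 8, each $\mathcal B_k$ is nonempty. Apply a Möbius map so that $\beta_k(o)\ge\varepsilon_*$.

The spherical length of $\Gamma_k$ is bounded, so $\Gamma_k$ misses a spherical ball of fixed radius. Rotate this ball to be centred at $\infty$. The knots now lie in a bounded set, and no subsequential limit is contained in a circle. By (a), their curvatures are bounded.

Applying (F2) to the stationary flows bounds all higher derivatives. With the chord-arc bound, this gives smooth subconvergence to a critical knot. By (F3), the energies along such a subsequence are eventually constant. So there are finitely many critical values in $[0,\Lambda]$. ∎

## 5. Knots near a fixed knot

Scale $\Sigma$ to have length one, and let $\sigma:\mathbb R/\mathbb Z\to\Sigma$ be an arclength parametrization.

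Let $\gamma:\mathbb R/\mathbb Z\to\Gamma$ have constant speed $L$ and unit tangent $\tau$. Let $V_\tau(s,w)$ be the variance of $\tau$ on the interval between $s$ and $s+w$. Then $|\gamma(s+w)-\gamma(s)|^2=L^2w^2(1-V_\tau)$. This identity, used in [B1, B3], gives

$$E(\Gamma)=\int_{\mathbb R/\mathbb Z}\int_{-1/2}^{1/2}\frac{f(V_\tau)}{w^2}\,dw\,ds,\qquad f(v)=\frac v{1-v}.\tag{14}$$

By Parseval's identity, $[\psi]^2:=\iint V_\psi\,w^{-2}$ is comparable to $\sum_n|n||\hat\psi(n)|^2$. Thus bounded energy makes the tangents precompact in $L^2$.

Consequently, if $\Gamma_k\to\Sigma$ in $d_H$ with bounded energy, then $L_k\to1$. With suitable base points, $\gamma_k\to\sigma$ uniformly and $\tau_k\to\sigma'$ in $L^2$.

Let $\vartheta$ be the $\mathbb R/\mathbb Z$-valued nearest-point coordinate on a tube about $\Sigma$. Using orthonormal normal frames, choose a diffeomorphism $\Phi$ from this tube to a tube about a round circle of length one, with $D\Phi\in SO(3)$ along $\Sigma$.

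**Lemma 11.** Let $\Gamma_k\to\Sigma$ in $d_H$, and suppose that $\mathcal E(\Gamma_k)$ or $\mathcal E(\Phi\Gamma_k)$ is bounded. Then

$$\mathcal E(\Gamma_k)-\mathcal E(\Phi\Gamma_k)\to\mathcal E(\Sigma),$$

and $[\Gamma_k]=[\Sigma]\#[\Phi\Gamma_k]$ for large $k$.

*Proof.* The energy argument is symmetric in the two tubes, so assume that $\mathcal E(\Gamma_k)$ is bounded. Both sequences are then uniformly chord-arc. Put $\rho=d_H(\Gamma_k,\Sigma)$. On $\Gamma_k$, the matrix $D\Phi$ is Lipschitz and lies within $O(\rho)$ of $SO(3)$.

Write the variance as half the mean of $|\tau(a)-\tau(b)|^2$. The variances $V,\tilde V$ of corresponding short arcs then satisfy

$$|\tilde V-V|\le C\big(\rho V+|w|\sqrt V+w^2\big).$$

Arclengths agree up to a factor $1+O(\rho)$, and $f$ is Lipschitz on the relevant range. By (14) and the Cauchy–Schwarz inequality, the contributions of $\{|w|<\epsilon\}$ to the two energies differ by $O(\rho+\sqrt\epsilon)$. The remaining contributions converge to those of $\Sigma$ and of the circle. Let $k\to\infty$ and then $\epsilon\to0$.

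The map $\vartheta\circ\gamma_k$ has degree one, and its total variation tends to $1$. So for large $k$ some normal disc meets $\Gamma_k$ exactly once, transversally. This gives the connected sum decomposition. ∎

In particular, by (F4),

$$\Gamma_k\to\Sigma,\quad[\Gamma_k]=J\#K\quad\Longrightarrow\quad\liminf\mathcal E(\Gamma_k)\ge E_*:=\mathcal E(\Sigma)+m(K).\tag{15}$$

For a knot in the tube, define

$$\mathcal A(\Gamma)=\int_\Gamma\operatorname{dist}(\cdot,\Sigma)\,d\vartheta .$$

This is the integral of a Lipschitz one-form. By Stokes' theorem, $|\mathcal A(\Gamma)-\mathcal A(\Gamma')|$ is at most $C$ times the area of any surface in the tube with boundary $\Gamma-\Gamma'$.

**Lemma 12.** If $\Gamma_k\to\Sigma$ with bounded energy, then $\mathcal E(\Gamma_k)\ge\mathcal E(\Sigma)-C|\mathcal A(\Gamma_k)|$ for large $k$.

*Proof.* Drop the index, and choose the base point so that $\vartheta(\gamma(0))=0$. Put $\phi=\gamma/L-\sigma$ and $\psi=\phi'=\tau-\sigma'$. We have

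$$V_\tau=V_{\sigma'}+2\operatorname{Cov}(\sigma',\psi)+V_\psi .$$

Since $f$ is convex and $f'\ge1$, (14) gives

$$\mathcal E(\Gamma)-\mathcal E(\Sigma)\ge[\psi]^2+2\iint f'(V_{\sigma'})\frac{\operatorname{Cov}(\sigma',\psi)}{w^2}.$$

The covariance equals $\int_0^1(\sigma'(s+\lambda w)-\overline{\sigma'})\cdot\psi(s+\lambda w)\,d\lambda$, where the bar denotes the mean. After a translation in $s$, the last term becomes $\int g\cdot\psi$, where

$$g(s)=\mathrm{p.v.}\int_{-1/2}^{1/2}G(s,w)\,\frac{dw}w$$

and $G$ is smooth. So $g$ is smooth. Integration by parts gives

$$\mathcal E(\Gamma)-\mathcal E(\Sigma)\ge[\psi]^2-C\|\phi\|_{L^1}.\tag{16}$$

Write $\vartheta$ also for $\vartheta\circ\gamma$, and write $\gamma=\sigma\circ\vartheta+n$. Differentiating gives

$$\vartheta'\,(1-n\cdot\sigma''\circ\vartheta)=L\,\tau\cdot\sigma'\circ\vartheta .$$

Put $b=\int|n|$ and $q=\int|\tau-\sigma'\circ\vartheta|^2$. Both tend to zero. Since $\int\vartheta'=1$, we obtain

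$$|L-1|+\|\vartheta'-1\|_{L^1}\le C(b+q).$$

Now $\mathcal A=\int|n|\vartheta'$ and $\|n\|_\infty\to0$, so $b\le2|\mathcal A|+q$. Moreover,

$$q\le2\|\psi\|_{L^2}^2+C\|\vartheta-\mathrm{id}\|_\infty^2\le2\|\psi\|_{L^2}^2+C(b+q)^2 .$$

Combining these estimates gives

$$\|\phi\|_{L^1}\le C(b+q)\le C\big(|\mathcal A|+\|\psi\|_{L^2}^2\big).$$

Splitting the Fourier series shows that $\|\psi\|_{L^2}^2\le\epsilon[\psi]^2+C_\epsilon\|\phi\|_{L^1}^2$ for each $\epsilon>0$. Since $\|\phi\|_{L^1}\to0$, we get $\|\phi\|_{L^1}\le C|\mathcal A|+C\epsilon[\psi]^2$ for large $k$. Insert this in (16), with $\epsilon$ small. ∎

## 6. The flow

Along the flow, $\frac d{dt}\mathcal E=-\|H\|^2$. Let $L_t$ be the length of $\Gamma_t$.

**Lemma 13.** For any two times $t,t'$,

$$\min\{d_H(\Gamma_t,\Gamma_{t'}),L_t,L_{t'}\}^3\le C\,|t-t'|\,|\mathcal E(\Gamma_t)-\mathcal E(\Gamma_{t'})| .$$

*Proof.* Let $\rho$ be a small constant times the minimum. After possibly exchanging $t$ and $t'$, there is $y\in\Gamma_t$ such that $B=B(y,\rho)$ misses $\Gamma_{t'}$.

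By the chord-arc bound, signed arclength from $y$ is $C$-Lipschitz on $\Gamma_t\cap B$. Extend it to a $C$-Lipschitz function $g$ on $\mathbb R^3$, and let $\alpha=(\rho-|x-y|)_+\,dg$. Then $\int_{\Gamma_t}\alpha\ge\rho^2$, $\int_{\Gamma_{t'}}\alpha=0$, and $|d\alpha|\le C\mathbf 1_B$. Stokes' theorem, applied after mollification, gives

$$\rho^2\le C\Big|\int_t^{t'}\!\!\int_{\Gamma_u\cap B}|H|\,ds\,du\Big|\le C\rho^{1/2}\Big|\int_t^{t'}\|H\|\,du\Big| .$$

The Cauchy–Schwarz inequality finishes the proof. ∎

### Proof of Theorem 1

Take $\Lambda=E_*+1$.

**Step 1: initial data.** Choose a knot of type $K$ with energy less than $m(K)+\varepsilon/2$. It has Möbius images of the same type converging to the circle $\Phi\Sigma$. To obtain them, send one of its points to $\infty$, scale down, and map the limiting line to the circle. By Lemma 11, their images under $\Phi^{-1}$ eventually lie in $\mathcal U_\varepsilon$. Openness follows from the $C^2$-continuity of $\mathcal E$.

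**Step 2: the type of the bubble.** By Lemma 11 there is $\rho_*>0$ with the following property. Every knot within distance $2\rho_*$ of $\Sigma$, with energy at most $\Lambda$, has type $J\#K'$ for some $K'$, and its energy is at least $\mathcal E(\Sigma)+m(K')-c_*/4$.

Suppose alternative (B) holds for knots $\Gamma_k$ of type $J\#K$ with $d_H(\Gamma_k,\Sigma)\le\rho_*$ and $\mathcal E(\Gamma_k)\le E_*+c_*/4$. We claim that for large $k$

$$[\Gamma_k^1]=K,\qquad[\Gamma_k^2]=J.\tag{17}$$

By (13), $\mathcal E(\Gamma_k^2)\le E_*-3c_*/4+o(1)$. So $[\Gamma_k^2]=J\#K'$ with $K'\ne K$. By (F4), $K=[\Gamma_k^1]\#K'$. Since $K$ is prime, (17) follows.

**Step 3: the existence time is short.** Suppose there are flows $\Gamma_t^j$, with $\Gamma_0^j\in\mathcal U_{1/j}$ and $j\to\infty$, that all exist on $[0,t_0]$. Let

$$D_j(t)=\mathcal E(\Gamma_0^j)-\mathcal E(\Gamma_t^j)=\int_0^t\|H\|^2 .$$

Use Lemma 13, continuity in time, and Stokes' theorem for $\mathcal A$. For $t$ below a fixed positive number and for large $j$, they give

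$$d_H(\Gamma_t^j,\Sigma)\le\frac1j+C\big(tD_j(t)\big)^{1/3},\qquad|\mathcal A(\Gamma_t^j)|\le\frac Cj+C\big(tD_j(t)\big)^{1/2}.\tag{18}$$

Pass to a subsequence such that $D_j(t)\to D(t)$ for all small $t$ of the form $2^{-i}$. By (15) and (18), $D(t)\to0$ as $t\to0$.

Put $G(t)=D(t)+t$. There are dyadic times $t_k\to0$ with $G(2t_k)\le4G(t_k)$. Otherwise we would have $G(t)=O(t^2)$, contradicting $G(t)\ge t$. Write $G_k=G(t_k)$, so that $t_k\le G_k\to0$.

For each $k$, choose $j\ge1/t_k$ so large that

$$D_j(2t_k)\le5G_k,\qquad D_j(t_k)\ge D(t_k)-t_k .$$

Then choose a time in $[t_k,2t_k]$ at which $\|H\|^2\le5G_k/t_k$. Call the knot at that time $\Gamma_k$. In the notation of Proposition 10, with $\Gamma_\infty=\Sigma$, we have

$$h_k^2\le C\frac{G_k}{t_k},\qquad\rho_k^3\le Ct_kG_k,\qquad\eta_k\le CG_k,\qquad|\mathcal A(\Gamma_k)|\le C(t_kG_k)^{1/2},$$

and

$$\mathcal E(\Gamma_k)\le E_*-G_k+3t_k.\tag{19}$$

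In particular, Proposition 10 applies.

Alternative (A) would give $\rho_k\max|\kappa|\le C\eta_k^{2/3}\to0$. Then $\Gamma_k$ would be almost straight on arcs much longer than $\rho_k$. To stay within $\rho_k$ of $\Sigma$, it would have to be transverse to all normal discs. It would thus be a graph over $\Sigma$ and have type $J$, whereas $J\#K\ne J$.

So (B) holds. Then $h_k\to\infty$, and therefore

$$t_k=o(G_k).\tag{20}$$

The knots $\Gamma_k$ and $\Gamma_k^2$ differ by a loop of length $O(r_k)$. Hence $\mathcal A(\Gamma_k^2)=\mathcal A(\Gamma_k)+O(r_k^2)$. Combining (13), (17) and Lemma 12 gives

$$\mathcal E(\Gamma_k)\ge m(K)+\mathcal E(\Sigma)-C(t_kG_k)^{1/2}-Cr_k^2+ca_k-CG_k^{14/13}.$$

Since $r_k^2=o(a_k)$, the repulsion term $ca_k$ absorbs $Cr_k^2$. Comparison with (19) gives

$$G_k\le3t_k+C(t_kG_k)^{1/2}+CG_k^{14/13}.$$

By (20), the right side is $o(G_k)$. This contradiction proves that $T\le t_0$ for small $\varepsilon$.

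**Step 4: pull-tight.** By Step 3 and Lemma 13, we may decrease $\varepsilon\le c_*/4$ so that every flow from $\mathcal U_\varepsilon$ stays as close to $\Sigma$ as we wish, in particular within $\rho_*$.

By Lemma 13, $\Gamma_t$ has a Hausdorff limit $\Gamma_T$ as $t\uparrow T$, and

$$d_H(\Gamma_t,\Gamma_T)^3=o(T-t).$$

Being close to $\Sigma$, this limit is neither a point nor a round circle.

Since $\int_0^T\|H\|^2<\infty$, there are times $t_k\uparrow T$ with $(T-t_k)h_k^2\to0$, where $h_k=1+\|H_{\Gamma_{t_k}}\|$. Proposition 10 therefore applies to $\Gamma_{t_k}$, with $\Gamma_\infty=\Gamma_T$.

Alternative (A), together with (F2), would give $T-t_k\ge ch_k^{-2}$, which is false. So (B) holds, and (17) proves assertion 1. Assertion 2 follows from

$$\max_{\Gamma_{t_k}}|\kappa|\ge\frac c{a_k}\ge\frac c{d_H(\Gamma_{t_k},\Gamma_T)} .\qquad∎$$

### Proof of Theorem 3

Take $\varepsilon$ as in Step 4. Suppose that $[\Gamma]=J\#K$, $d_H(\Gamma,\Sigma)<\varepsilon$, and $\mathcal E(\Gamma)\le m(J)+m(K)$. Since $m(J)\le\mathcal E(\Sigma)$, we have $\Gamma\in\mathcal U_\varepsilon$.

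The flow from $\Gamma$ becomes singular, so it is not stationary. By (13) and (17), at the times of Step 4,

$$\mathcal E(\Gamma)>\lim_{k\to\infty}\mathcal E(\Gamma_{t_k})\ge m(K)+m(J).$$

This is a contradiction. ∎
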